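\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{{\bf Upper Bounds on Nearly Orthogonal Sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A set of non-self-orthogonal vectors of $\F^d$ is $k$-nearly orthogonal if no $k+1$ of its members are pairwise non-orthogonal. We show that over every field such a set has $O_k(d^{(3k+2)/4})$ members, a polynomial improvement of the Ramsey bound $O(d^k)$ for every $k\ge3$. Over the reals we prove the bound $(4d)^{(1/3-c)k}$ for an absolute constant $c>0$ and all large $k$. We also prove that an $n$-vertex graph with independence number at most $k$ has Lov\'asz number at most $8n^{1-(2+c)/k}$. Thus neither the bound of Balla, Letzter, and Sudakov (2020) nor that of Alon and Kahale (1998) is tight for large $k$. For real unit vectors whose nonzero inner products have boundedly many orders of magnitude, we reduce the exponent to $o(k)$. Finally, for $d=k$, real sets have size $2^{O(\sqrt{k\log k})}$, whereas over finite fields the maximum is $2^{\Theta(k)}$. The proofs use a rank identity for cliques and the von Neumann entropy of moment tensors.
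\end{abstract}

\section{Introduction}

Let $\F$ be a field, and equip $\F^d$ with the form $\ip{x}{y}=\sum_i x_iy_i$. A set $\calG\subseteq\F^d$ is \emph{$k$-nearly orthogonal} if $\ip{x}{x}\ne0$ for all $x\in\calG$, and among any $k+1$ members of $\calG$ there are two with $\ip{x}{y}=0$. Write $\alpha(d,k,\F)$ for the largest size of such a set.

Pairwise orthogonal members of $\calG$ are linearly independent. The non-orthogonality graph of $\calG$ therefore has independence number at most $d$ and clique number at most $k$, and Ramsey's theorem gives
\begin{equation}\label{eq:ramsey}
\alpha(d,k,\F)<R(d+1,k+1)\le\binom{d+k}{k}.
\end{equation}
Brada\v{c}~\cite{Bradac} recently proved that $R(d+1,k+1)=d^{k-o(1)}$ for fixed $k$. A polynomial improvement of~\eqref{eq:ramsey} must consequently use more about the vectors than these two graph parameters.

The real case of the problem is due to Erd\H{o}s. Rosenfeld~\cite{Rosenfeld} proved that $\alpha(d,2,\R)=2d$. Answering a question of F\"uredi and Stanley~\cite{FS}, Alon and Szegedy~\cite{AS} constructed sets of size $d^{\Omega(\log k/\log\log k)}$. In the other direction, Balla, Letzter, and Sudakov~\cite{BLS} showed that for fixed $k$,
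\begin{equation}\label{eq:BLS}
\alpha(d,k,\R)\le O(d^{(k+1)/3}).
\end{equation}
A closely related theorem of Alon and Kahale~\cite{AK} bounds the Lov\'asz number~\cite{Lovasz} of an $n$-vertex graph $G$ with independence number at most $k$ by
\begin{equation}\label{eq:AK}
\vartheta(G)\le O(n^{1-2/(k+1)}).
\end{equation}
Both bounds are tight for $k=2$, the second by a construction of Alon~\cite{Alon}.

The problem over finite fields was raised by Codenotti, Pudl\'ak, and Resta~\cite{CPR}, who were motivated by matrix rigidity. Chawin and Haviv~\cite{CH} proved that
\begin{equation}\label{eq:CH}
\alpha(d,k,\F_2)\ge d^{\Omega(k/\log k)}\qquad\text{for all }d\ge k\ge2,
\end{equation}
and Haviv, Mattheus, Milojevi\'c, and Wigderson~\cite{HMMW} obtained the same bound in every fixed positive characteristic. These papers compare~\eqref{eq:CH} with the upper bound~\eqref{eq:ramsey}.

\subsection{Our Contribution}

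We improve each of \eqref{eq:ramsey}, \eqref{eq:BLS}, and~\eqref{eq:AK} by a polynomial factor. The first result holds over all fields.

\begin{theorem}\label{thm:fields}
For every field $\F$ and all positive integers $d$ and $k$,
\[\alpha(d,k,\F)\le 2k^2\cdot d^{(3k+2)/4}.\]
For odd $k$, the exponent can be replaced by $(3k+1)/4$.
\end{theorem}

For example, $\alpha(d,3,\F)\le O(d^{5/2})$, while $R(d+1,4)=d^{3-o(1)}$. The next two results concern the real field.

\begin{theorem}\label{thm:real}
There are constants $c>0$ and $k_0$ such that for all $k\ge k_0$ and $d\ge1$,
\[\alpha(d,k,\R)\le(4d)^{(1/3-c)k}.\]
\end{theorem}

\begin{theorem}\label{thm:theta}
There are constants $c>0$ and $k_0$ such that for all $k\ge k_0$, every $n$-vertex graph $G$ with independence number at most $k$ satisfies
\[\vartheta(G)\le 8\cdot n^{1-(2+c)/k}.\]
\end{theorem}

Both theorems rest on one inequality, Lemma~\ref{lem:key}. The same inequality shows that a real construction of size $d^{\Omega(k)}$, if there is one, needs inner products of unboundedly many orders of magnitude.

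\begin{theorem}\label{thm:scales}
For every integer $L\ge1$ and every $\eps>0$ there is a constant $C$ with the following property. Let $\Lambda\ge1$, and let $\calG\subseteq\R^d$ be a $k$-nearly orthogonal set of unit vectors. Suppose that the nonzero values $|\ip{x}{y}|$, for $x,y\in\calG$, lie in $L$ intervals of the form $[r,\Lambda r]$. Then
\[|\calG|\le(2\Lambda)^{Ck}\cdot d^{\eps k+C}.\]
\end{theorem}

Our last result, which has a short proof, shows that~\eqref{eq:CH} is false over the reals.

\begin{theorem}\label{thm:diagonal}
For all $d\ge1$ and $k\ge2$, it holds that $\alpha(d,k,\R)\le2^{O(\sqrt{d\log k}+\log k)}$.
\end{theorem}

In particular, for fixed $\eps>0$ and $k\le d\le k^{2-\eps}$, we have $\alpha(d,k,\R)=2^{o(k)}$, whereas $\alpha(d,k,\F_2)\ge2^{\Omega(k)}$.

These results fall short of the main question, which is whether, for $d$ large compared to $k$, the exponent of $d$ grows linearly in $k$. We do not decide this over any field. Theorem~\ref{thm:scales} gives a negative answer only under its additional hypothesis, and the constants $c$ that we obtain in Theorems~\ref{thm:real} and~\ref{thm:theta} are extremely small.

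\subsection{Proof Overview}

For Theorem~\ref{thm:fields}, let $k=2j-1$. Consider the matrix indexed by $j$-cliques of the non-orthogonality graph whose entry at a pair of cliques is the product of the $j^2$ inner products between them. It vanishes on disjoint pairs, since these would otherwise form a clique of size $k+1$. Inclusion--exclusion over the shared vertices then expresses a nonsingular diagonal matrix as a sum of matrices of small rank. This bounds the number of $j$-cliques from above, and Tur\'an's theorem bounds it from below.

Over the reals, we first reduce the task to showing that complete bipartite subgraphs of a large fixed size are abundant. Let $\delta$ be their density per edge, and let $\mu_p$ be the $L_p$ norm of the inner product of two random members of the set. H\"older's inequality gives, roughly,
\[(\delta d)^{-1/2}\le\mu_p\le\delta\]
for all large $p$ in a long range. Hence $\delta\ge d^{-1/3}$, which corresponds to~\eqref{eq:BLS}. If this is nearly tight, then $\mu_p$ is nearly constant in that range.

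The key lemma states that nearly constant moments force $\delta$ to be much larger. To prove it, we regard the moment tensor $\E\,x^{\otimes J}$ as a symmetric quantum state on $J$ sites, and arrange $a^2$ of the sites in a grid. A weighted count of copies of $K_{a,a}$ is the trace of a product of two operators, one factoring over the rows of the grid and one over the columns. The Golden--Thompson inequality bounds this trace from below in terms of the entropies of $a$ sites and of $a^2$ sites. The resulting loss telescopes along $a,a^2,a^4,\ldots$, so it is small for some $a$.

\subsection{Related Work}

Graphs with small cliques and low rank are studied in the Rank--Ramsey problem of Beniamini, Linial, and Shraibman~\cite{BLSh}, and they arise in explicit constructions of Ramsey graphs, such as that of Verbeken~\cite{Verbeken}. The proof of Theorem~\ref{thm:fields} is in the spirit of the Bruen--Ott bound on ranks of incidence matrices~\cite{BO} and of the rank bound on fooling sets~\cite{DHS}. Expanding a distinctness condition by inclusion--exclusion inside a rank argument also appears in the work of Naslund~\cite{Naslund}.

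Several ingredients of Section~\ref{sec:real} are standard. Densities of complete bipartite graphs are the grid norms of Kelley, Lovett, and Meka~\cite{KLM}, and the passage from them to cliques is a form of dependent random choice~\cite{FoxS}. Telescoping the entropies of a symmetric state is familiar from correlation rounding and quantum de Finetti theorems~\cite{RT,BH}. A hypothesis of slowly growing moments appears in additive combinatorics in the theorem of Bateman and Katz on non-smoothing sets~\cite{BK}. The proof of Theorem~\ref{thm:diagonal} is a variant of the random-direction rounding of Karger, Motwani, and Sudan~\cite{KMS}.

\subsection{Outline}

Section~\ref{sec:prelim} contains two counting statements about graphs. Theorem~\ref{thm:fields} is proved in Section~\ref{sec:fields}. Section~\ref{sec:real} proves the key lemma and the remaining theorems.

\section{Preliminaries}\label{sec:prelim}

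Logarithms are natural unless a base is shown. The \emph{graph of} a finite family of non-self-orthogonal vectors has one vertex for each member, and two vertices are adjacent if their inner product is nonzero. Every vertex is thus adjacent to itself, and we keep this convention for all graphs in this section. Cliques and independent sets consist of distinct vertices.

For a vertex set $U$, let $N_s(U)$ be the number of $s$-tuples in $U^s$ whose entries are pairwise adjacent, with repetitions allowed. Set $N_0(U)=1$.

\begin{claim}\label{claim:count}
If a graph has independence number at most $d$, then $N_{s+1}(U)\ge|U|\cdot d^{-s}\cdot N_s(U)$ for every nonempty vertex set $U$ and every $s\ge0$.
\end{claim}

\begin{proof}
Tur\'an's theorem gives $N_2(W)\ge|W|^2/d$ for every vertex set $W$. For $s\ge1$, let $x$ range over the tuples counted by $N_{s-1}(U)$, and let $W_x$ be the common neighborhood of $x$ in $U$. By the Cauchy--Schwarz inequality,
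\[N_{s+1}(U)=\sum_xN_2(W_x)\ge\frac1d\sum_x|W_x|^2\ge\frac{N_s(U)^2}{d\cdot N_{s-1}(U)}.\]
The claim follows by induction from $N_1(U)/N_0(U)=|U|$.
\end{proof}

Choose $x_1,\ldots,x_a,y_1,\ldots,y_b$ uniformly and independently from a nonempty set $U$. Let $t_{a,b}(U)$ be the probability that every $x_i$ is adjacent to every $y_j$, and put
\[\beta_a(U)=t_{a,a}(U)^{1/a^2}.\]
Since $t_{a,b}(U)=\E_x(|W_x|/|U|)^b$, Jensen's inequality shows that $t_{a,b}(U)^{1/(ab)}$ is non-decreasing in $b$, and by symmetry also in $a$. In particular, $\beta_a(U)$ is non-decreasing in $a$.

\begin{lemma}\label{lem:reduction}
Let $\ell\ge2$ be an integer, and let $d\ge1$ and $0<\delta\le1$. Suppose that an $n$-vertex graph has clique number at most $k$ and independence number at most $d$, and that $\beta_\ell(U)\ge\delta$ for every nonempty vertex set $U$. Then
\[n\le(4d/\delta)^{\ell^3}\cdot(4d)^{k/\ell}\cdot\delta^{-k}.\]
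\end{lemma}

\begin{proof}
Put $s=\ell^2$, $n_0=(4d/\delta)^{\ell^3}$, and $\gamma=\delta^\ell/(4d)$. We first show that every set $U$ with $|U|\ge n_0$ contains an $\ell$-clique that has at least $\gamma|U|$ common neighbors in $U$ outside the clique.

Choose $x\in U^\ell$ and $y\in U^s$ uniformly and independently. Apply Claim~\ref{claim:count} to the common neighborhood of $y$. It shows that the entries of $x$ are adjacent to each other and to all entries of $y$ with probability at least
\[d^{-\ell^2/2}\cdot t_{\ell,s}(U)\ge d^{-\ell^2/2}\cdot\delta^{\ell s}.\]
The probability that $x$ has a repeated entry is at most $\ell^2/(2|U|)$, which is at most half of the right-hand side. Hence some $\ell$-clique has a common neighborhood $W\subseteq U$ with
\[(|W|/|U|)^s\ge\tfrac12\cdot d^{-\ell^2/2}\cdot\delta^{\ell s}.\]
This gives $|W|\ge2\gamma|U|$. Since $\gamma|U|\ge\ell$, at least $\gamma|U|$ vertices of $W$ lie outside the clique.

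If $n\ge n_0\gamma^{-k/\ell}$, we can apply this step $\lfloor k/\ell\rfloor+1$ times, each time inside the set of common neighbors just found. The result is a clique of size larger than $k$, a contradiction.
\end{proof}

\section{Nearly Orthogonal Sets over General Fields}\label{sec:fields}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Suppose first that $k=2j-1$. Let $\calG\subseteq\F^d$ be a $k$-nearly orthogonal set of size $n$, and write $N_s=N_s(\calG)$. We prove that
\begin{equation}\label{eq:odd}
n<2j^2\cdot d^{(3j-1)/2},
\end{equation}
which gives the theorem for odd $k$.

Consider any partition $\calG=V_1\cup\cdots\cup V_j$. For $S\subseteq[j]$, let $\calF_S$ be the set of tuples $(x_a)_{a\in S}$ of pairwise non-orthogonal vectors with $x_a\in V_a$. For each $S$, define a matrix $K_S$, with rows and columns indexed by $\calF_{[j]}$, by
\[K_S(x,y)=\prod_{a,b\in[j]}\ip{x_a}{y_b}\cdot\prod_{a\in S}\mathbf 1[x_a=y_a].\]
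If $x_a\ne y_a$ for all $a$, then $x$ and $y$ together consist of $k+1$ distinct vectors. Two of them are orthogonal, and one of the two must come from $x$ and the other from $y$. Therefore
\begin{equation}\label{eq:identity}
\sum_{S\subseteq[j]}(-1)^{|S|}K_S(x,y)=\prod_{a,b\in[j]}\ip{x_a}{y_b}\cdot\prod_{a\in[j]}\big(1-\mathbf 1[x_a=y_a]\big)=0.
\end{equation}

The matrix $K_{[j]}$ is diagonal with nonzero diagonal entries, so its rank is $|\calF_{[j]}|$. For general $S$, the matrix $K_S$ is block diagonal, with at most one block for each member of $\calF_S$. Within a block, a factor $\ip{x_a}{y_b}$ with $a\in S$ depends only on the column, and a factor with $b\in S$ depends only on the row. Up to scaling rows and columns, the block is thus an entrywise product of $(j-|S|)^2$ matrices of rank at most $d$. Hence $\rank K_S\le|\calF_S|\cdot d^{(j-|S|)^2}$, and~\eqref{eq:identity} yields
\begin{equation}\label{eq:rank}
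|\calF_{[j]}|\le\sum_{S\subsetneq[j]}|\calF_S|\cdot d^{(j-|S|)^2}.
\end{equation}

Now assign the vectors to the parts uniformly and independently. Then $\E|\calF_S|\le j^{-|S|}N_{|S|}$. At most $\binom j2N_{j-1}$ of the tuples counted by $N_j$ have a repeated entry, so $\E|\calF_{[j]}|\ge j^{-j}\big(N_j-\binom j2N_{j-1}\big)$. Taking expectations in~\eqref{eq:rank} gives
\begin{equation}\label{eq:average}
N_j-\binom j2N_{j-1}\le\sum_{\tau=1}^j\binom j\tau j^\tau\cdot N_{j-\tau}\cdot d^{\tau^2}.
\end{equation}
Suppose that~\eqref{eq:odd} fails. By Claim~\ref{claim:count}, for $1\le\tau\le j$,
\[\frac{N_j}{N_{j-\tau}}\ge\Big(n\cdot d^{-(2j-\tau-1)/2}\Big)^\tau\ge\Big(2j^2\cdot d^{(j+\tau)/2}\Big)^\tau\ge(2j^2)^\tau\cdot d^{\tau^2}.\]
The left-hand side of~\eqref{eq:average} is then at least $\frac34N_j$. The right-hand side is at most
\[\Big(\big(1+\tfrac1{2j}\big)^j-1\Big)N_j\le(\sqrt e-1)N_j<\tfrac34N_j.\]
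This contradiction proves~\eqref{eq:odd}.

Finally, let $k$ be even. Since $N_2\ge n^2/d$, some vector is non-orthogonal to at least $n/d-1$ others, and these form a $(k-1)$-nearly orthogonal set. By~\eqref{eq:odd} with $j=k/2$,
\[n\le d\cdot\Big(\tfrac12k^2d^{(3k-2)/4}+1\Big)\le2k^2\cdot d^{(3k+2)/4}.\qedhere\]
\end{proof}

\section{Nearly Orthogonal Sets over the Reals}\label{sec:real}

In this section $U$ is a nonempty finite family of real unit vectors, possibly with repetitions. The symbols $x,y,x_i,y_j$ under an expectation denote independent uniform members of $U$. We write $\beta_a=\beta_a(U)$, and for $p\ge1$,
\[m_p=\E|\ip{x}{y}|^p,\qquad\mu_p=m_p^{1/p},\qquad u_p=\log(1/\mu_p).\]
The numbers $u_p$ are finite, nonnegative, and non-increasing in $p$. If the vectors lie in $\R^d$, then $m_2=\Tr\big((\E\,xx^T)^2\big)\ge1/d$, so
\begin{equation}\label{eq:welch}
u_p\le\tfrac12\log d\qquad\text{for all }p\ge2.
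\end{equation}

\subsection{Trace Inequalities}

A \emph{state} is a positive semidefinite matrix $\omega$ of trace $1$. Its von Neumann entropy is $S(\omega)=-\Tr(\omega\log\omega)\ge0$. The logarithm of a positive semidefinite matrix is taken on its range.

\begin{lemma}\label{lem:trace}
Let $\omega$ be a state, and let $A$ and $B$ be positive semidefinite matrices whose ranges contain the range of $\omega$. Then for $r\in\{1,2\}$,
\[\log\Tr\big((AB)^r\big)\ge S(\omega)+r\cdot\Tr\big(\omega(\log A+\log B)\big).\]
\end{lemma}

\begin{proof}
We use two classical facts about symmetric matrices $H$ and $H'$. The Gibbs variational principle states that $\log\Tr e^H\ge S(\omega)+\Tr(\omega H)$. The Golden--Thompson inequality, in its form for Schatten norms, states that $\Tr e^{r(H+H')}\le\Tr\big((e^He^{H'})^r\big)$ (see~\cite[Section~IX.3]{Bhatia} and~\cite{Araki}). Together they prove the lemma for positive definite $A$ and $B$. In general, add $\eps I$ to both matrices and let $\eps$ tend to $0$.
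\end{proof}

\subsection{A Key Lemma}

\begin{lemma}\label{lem:key}
Let $b\ge2$ and $R\ge1$ be integers, and let $J\ge2b^{2^R}$ be an even integer. Then
\[\log\frac1{\beta_J}\le\frac4R\cdot u_{2J}+\frac{8J}b\cdot(u_J-u_{2J}).\]
\end{lemma}

\begin{proof}
Put $\Delta=J(u_J-u_{2J})\ge0$. The tensor $\psi=\E\,x^{\otimes J}$ has squared norm $m_J$, so $\psi\psi^T/m_J$ is a state. It is invariant under permutations of the $J$ tensor factors. Its partial trace onto any $a$ of them is
\[\omega_a=\frac1{m_J}\,\E\Big[\ip{x}{y}^{J-a}\cdot x^{\otimes a}(y^{\otimes a})^T\Big].\]
Define also the state $\rho_a=\E\big[x^{\otimes a}(x^{\otimes a})^T\big]$. Its range is spanned by the vectors $x^{\otimes a}$ with $x\in U$, and so contains the range of $\omega_a$. Write
\[S_a=S(\omega_a)\qquad\text{and}\qquad Q_a=\Tr(\omega_a\log\rho_a).\]

We first prove that for $1\le a<J$,
\begin{equation}\label{eq:merit}
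S_a+2Q_a\ge-2a\cdot u_{2J}-2\Delta.
\end{equation}
Let $L_2(U)$ be the space of real functions on $U$ with the uniform probability measure. Let $F$ map a tensor $v$ of order $a$ to the function $x\mapsto\ip{x^{\otimes a}}{v}$. Let $K$ be the self-adjoint operator on $L_2(U)$ given by $Kf(x)=\E_y\big[\ip{x}{y}^{J-a}f(y)\big]$. Then $\rho_a=F^*F$ and $\omega_a=F^*KF/m_J$. If $\rho_a^+$ is the pseudo-inverse of $\rho_a$, then $P=F\rho_a^+F^*$ is an orthogonal projection. Consequently,
\[\Tr\big((\omega_a\rho_a^+)^2\big)=\frac{\Tr\big((PKP)^2\big)}{m_J^2}\le\frac{\Tr(K^2)}{m_J^2}=\frac{m_{2J-2a}}{m_J^2}\le\frac{\mu_{2J}^{2J-2a}}{\mu_J^{2J}}=e^{2a\cdot u_{2J}+2\Delta}.\]
On the other hand, Lemma~\ref{lem:trace} with $r=2$, $\omega=A=\omega_a$, and $B=\rho_a^+$ shows that the logarithm of the left-hand side is at least $-S_a-2Q_a$. This proves~\eqref{eq:merit}.

Lemma~\ref{lem:trace} with $r=1$, $\omega=\omega_a$, $A=\rho_a$, and $B=I$ gives $S_a+Q_a\le0$. Together with~\eqref{eq:merit}, this implies that
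\begin{equation}\label{eq:entropy}
S_a\le-(S_a+2Q_a)\le2a\cdot u_{2J}+2\Delta.
\end{equation}

Next, suppose that $2a^2\le J$, and index $a^2$ of the tensor factors by the cells of an $a\times a$ grid. Let $A$ be the tensor product of $a$ copies of $\rho_a$, one acting on each row. Let $B$ be the corresponding product over the columns. Then
\[\Tr(AB)=\E\prod_{i,j\in[a]}\ip{x_i}{y_j}^2.\]
The ranges of $A$ and $B$ contain $x^{\otimes a^2}$ for every $x\in U$, and hence contain the range of $\omega_{a^2}$. The partial trace of $\omega_{a^2}$ onto any row or column is $\omega_a$, so
\[\Tr(\omega_{a^2}\log A)=\Tr(\omega_{a^2}\log B)=aQ_a.\]
Lemma~\ref{lem:trace} with $r=1$, followed by~\eqref{eq:merit}, now gives
\[\log\Tr(AB)\ge S_{a^2}+2aQ_a\ge S_{a^2}-aS_a-2a^2u_{2J}-2a\Delta.\]
The product $\prod_{i,j}\ip{x_i}{y_j}$ is nonzero with probability $\beta_a^{a^2}$. By the Cauchy--Schwarz and H\"older inequalities,
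\[\Tr(AB)\le\beta_a^{a^2/2}\cdot\Big(\E\prod_{i,j}\ip{x_i}{y_j}^4\Big)^{1/2}\le\beta_a^{a^2/2}\cdot\mu_{4a^2}^{2a^2}\le\beta_J^{a^2/2}\cdot\mu_{2J}^{2a^2}.\]
Comparing the two estimates, we obtain
\begin{equation}\label{eq:grid}
\frac12\log\frac1{\beta_J}\le\frac{S_a}a-\frac{S_{a^2}}{a^2}+\frac{2\Delta}a.
\end{equation}

Finally, average~\eqref{eq:grid} over $a=b^{2^i}$ for $0\le i<R$. Each of these values satisfies $2a^2\le J$. The entropy terms telescope, and entropy is nonnegative, so~\eqref{eq:entropy} yields
\[\frac12\log\frac1{\beta_J}\le\frac{S_b}{Rb}+\frac{2\Delta}b\le\frac{2u_{2J}}R+\frac{4\Delta}b.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:real}}

To apply Lemma~\ref{lem:key}, we need an upper bound on the high moments.

\begin{lemma}\label{lem:high}
For every even integer $a\ge2$, it holds that $2u_a\ge(1-1/a)\cdot\log(1/\beta_a)+u_{a^3}$.
\end{lemma}

\begin{proof}
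Choose $z\in U$ for which $\nu=(\E_x\ip{z}{x}^a)^{1/a}$ is at least $\mu_a$, and put $f(x)=\ip{z}{x}^{a-1}$. Then $\|f\|_{a/(a-1)}=\nu^{a-1}$, and
\[I:=\E\big[f(x)f(y)\ip{x}{y}\big]=\big\|\E[f(x)x]\big\|^2\ge\ip{z}{\E[f(x)x]}^2=\nu^{2a}.\]
Put $T=\E\prod_{i,j\in[a]}\ip{x_i}{y_j}$. Since $a$ is even, two applications of H\"older's inequality give
\begin{align*}
I^a&\le\nu^{a(a-1)}\cdot\E_x\big(\E_y[f(y)\ip{x}{y}]\big)^a\\
&=\nu^{a(a-1)}\cdot\E_{y_1,\ldots,y_a}\Big[\prod_jf(y_j)\cdot\E_x\prod_j\ip{x}{y_j}\Big]\le\nu^{2a(a-1)}\cdot T^{1/a}.
\end{align*}
Therefore $\mu_a^2\le\nu^2\le T^{1/a^2}$. By H\"older's inequality again,
\[T\le\beta_a^{a^2(1-1/a)}\cdot\Big(\E\prod_{i,j}|\ip{x_i}{y_j}|^a\Big)^{1/a}\le\beta_a^{a^2(1-1/a)}\cdot\mu_{a^3}^{a^2}.\]
Taking logarithms completes the proof.
\end{proof}

Combining the last two lemmas gives an inequality that does not involve the dimension.

\begin{lemma}\label{lem:gain}
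There are absolute constants $\eta>0$ and $\ell_0$ such that for every family $U$, every integer $\ell\ge\ell_0$, and $q\in\{1,2\}$,
\[u_q\ge\Big(1+\frac1q+\eta\Big)\cdot\log\frac1{\beta_\ell}.\]
\end{lemma}

\begin{proof}
Set $R=32$, $b=96$, $J=2b^{2^R}$, and $\eta=1/J$. Let $a_i=(2J)^{3^i}$ and $\ell_0=a_J$. Write $D=\log(1/\beta_\ell)$, so that $\log(1/\beta_a)\ge D$ for all $a\le\ell$.

By Lemma~\ref{lem:high}, for $0\le i<J$ we have $u_{a_i}\ge\frac12\big(1-\frac1{2J}\big)D+\frac12u_{a_{i+1}}$. Iterating and using $u_{a_J}\ge0$, we get
\begin{equation}\label{eq:lower}
u_{2J}\ge\Big(1-\frac1{2J}\Big)\big(1-2^{-J}\big)D\ge\Big(1-\frac1J\Big)D.
\end{equation}
Suppose for contradiction that $u_q<(1+1/q+1/J)D$. In particular, $D>0$. The inner product $\ip{x}{y}$ is nonzero with probability $\beta_1$, so H\"older's inequality gives $\mu_q\le\beta_1^{1/q-1/J}\mu_J$. Hence
\[u_J\le u_q-\Big(\frac1q-\frac1J\Big)D<\Big(1+\frac2J\Big)D.\]
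It follows that $u_{2J}\le2D$ and, by~\eqref{eq:lower}, that $J(u_J-u_{2J})\le3D$. Lemma~\ref{lem:key} now gives
\[D\le\log\frac1{\beta_J}\le\frac{8D}{32}+\frac{24D}{96}=\frac D2,\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $\calG\subseteq\R^d$ be $k$-nearly orthogonal, and scale its members to unit length. Fix $\ell\ge\ell_0$ so large that $\frac1\ell+\frac1{3+2\eta}<\frac13$. By~\eqref{eq:welch} and Lemma~\ref{lem:gain} with $q=2$, every nonempty subfamily $U$ satisfies $\beta_\ell(U)\ge d^{-1/(3+2\eta)}$. Lemma~\ref{lem:reduction} gives
\[|\calG|\le(4d)^{2\ell^3+k/\ell+k/(3+2\eta)}.\]
For a suitable constant $c>0$ and all large $k$, the exponent is at most $(1/3-c)k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scales}}

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
Put $R=\lceil5/\eps\rceil$ and $q_0=2$. For $0\le i<L$, define
\[b_i=Rq_i,\qquad J_i=2b_i^{2^R},\qquad q_{i+1}=2J_i,\]
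and let $\ell=q_L$. These integers depend only on $L$ and $\eps$.

Fix a nonempty set $U\subseteq\calG$. Assign each non-orthogonal pair in $U^2$ to one of the given intervals $[r_h,\Lambda r_h]$ that contains the absolute value of its inner product. Let $\pi_h$ be the fraction of all pairs that are assigned to the $h$th interval, and discard the intervals with $\pi_h=0$. Then $r_h\le1$, and for every $p\ge1$,
\begin{equation}\label{eq:levels}
\max_h\pi_hr_h^p\le m_p\le L\Lambda^p\cdot\max_h\pi_hr_h^p.
\end{equation}
The function $p\mapsto\max_h\log(\pi_hr_h^p)$ is a maximum of at most $L$ affine functions, so it has at most $L-1$ breakpoints. Hence, for some $i<L$, a single index $h$ attains the maximum throughout $[q_i,q_{i+1}]$. Write $q,b,J,\pi,r$ for the corresponding parameters.

By~\eqref{eq:welch} and~\eqref{eq:levels} at $p=q$, we have $d^{-q/2}\le L\Lambda^q\pi$. Using this and~\eqref{eq:levels} at $p=J$ and $p=2J$, we obtain
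\[J(u_J-u_{2J})=\log\frac{\sqrt{m_{2J}}}{m_J}\le\frac12\log\frac L\pi+J\log\Lambda\le\log L+2J\log\Lambda+\frac q4\log d.\]
Lemma~\ref{lem:key}, together with~\eqref{eq:welch} and $b=Rq$, now gives
\[\log\frac1{\beta_\ell(U)}\le\log\frac1{\beta_J(U)}\le\frac4R\log d+C'\log(2\Lambda),\]
where $C'$ depends only on $L$ and $\eps$. Apply Lemma~\ref{lem:reduction} with $\delta=d^{-4/R}(2\Lambda)^{-C'}$. Since $4/R+1/\ell\le5/R\le\eps$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diagonal}}

\begin{proof}[Proof of Theorem~\ref{thm:diagonal}]
We may assume that $d\ge2$. Let $\calG\subseteq\R^d$ be a $k$-nearly orthogonal set of size $n$, with its members scaled to unit length. Put $\kappa=\log_2(2k)$ and $t=\lceil\sqrt{d\kappa}+2\kappa\rceil$. Choose a uniformly random unit vector $g$, and give each $x\in\calG$ the weight $w_x=\ip{g}{x}^{2t}$.

The Motzkin--Straus theorem~\cite{MS} states that in a graph with clique number at most $k$, the sum of $w_xw_y$ over ordered pairs of distinct adjacent vertices is at most $(1-1/k)(\sum_xw_x)^2$. Hence
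\begin{equation}\label{eq:MS}
\frac1k\Big(\sum_xw_x\Big)^2\le\sum_xw_x^2+\sum_{\ip{x}{y}=0}w_xw_y.
\end{equation}
Let $P_s=d(d+2)\cdots(d+2s-2)$. The moments of $g$ are $\E[g_1^{2a}g_2^{2b}]=(2a-1)!!\,(2b-1)!!/P_{a+b}$. Moreover,
\[\frac{(4t-1)!!}{((2t-1)!!)^2}=\binom{4t}{2t}\Big/\binom{2t}{t}\le4^t.\]
Take expectations in~\eqref{eq:MS}, and apply Jensen's inequality on the left. This gives
\[\frac1k\cdot\frac{P_{2t}}{P_t^2}\le\frac{4^t}n+1.\]
By the choice of $t$,
\[\frac{P_{2t}}{P_t^2}\ge\Big(1+\frac{2t}{d+2t}\Big)^t\ge2^{2t^2/(d+2t)}\ge2k.\]
Therefore $n\le4^t$, as required.
\end{proof}

\subsection{The Lov\'asz Number}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
By a theorem of Lov\'asz~\cite{Lovasz}, there are unit vectors $h$ and $(x_v)_{v\in V(G)}$ such that $\ip{x_v}{x_w}=0$ for every edge $vw$ of $G$, and $\vartheta(G)=\sum_v\ip{h}{x_v}^2$. Since $G$ has independence number at most $k$, no $k+1$ members of this family are pairwise non-orthogonal.

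Put $d=2n/\vartheta(G)\ge2$, and let $U_0$ be the subfamily of those $x_v$ with $\ip{h}{x_v}^2\ge1/d$. The other vectors contribute at most $n/d=\vartheta(G)/2$ to the sum, so $|U_0|\ge n/d$. After changing signs, we may assume that $\ip{h}{x}\ge d^{-1/2}$ for all $x\in U_0$. By Bessel's inequality, at most $d$ members of $U_0$ are pairwise orthogonal.

Every nonempty $U\subseteq U_0$ satisfies
\[m_1\ge\E\ip{x}{y}=\|\E\,x\|^2\ge\ip{h}{\E\,x}^2\ge1/d.\]
Fix $\ell\ge\ell_0$ so large that $\frac1\ell+\frac1{2+\eta}<\frac12$. Lemma~\ref{lem:gain} with $q=1$ shows that $\beta_\ell(U)\ge d^{-1/(2+\eta)}$. Applying Lemma~\ref{lem:reduction} to the graph of $U_0$, we obtain
\[n\le d\cdot|U_0|\le(4d)^{1+2\ell^3+k/\ell+k/(2+\eta)}\le(4d)^{k/(2+c)}\]
for a suitable constant $c>0$ and all large $k$. Thus $\vartheta(G)=2n/d\le8\cdot n^{1-(2+c)/k}$.
\end{proof}

\end{document}
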